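\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\ld}{\widehat\varphi}

\title{Reweighted Spectral Bounds Without the Logarithms:\\
Optimal Separators for Minor-Free Graphs in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the semidefinite program behind reweighted spectral partitioning has value $\OO(h^2/n)$ on every $n$-vertex $K_h$-minor-free graph, even when it is restricted to one dimension. This is optimal, and it removes a factor of $\log^2h$ from the best previous bound. More generally, the $k$th Laplacian eigenvalue of such a graph with maximum degree $\Delta$ is $\OO(\Delta h^2k/n)$, which answers a question of Kolbe and Spalding-Jamieson.

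The proof gives one deterministic polynomial-time algorithm that finds $\frac23$-balanced vertex separators of the optimal size $\OO(h\sqrt n)$ in $K_h$-minor-free graphs and $\OO(\sqrt{gn})$ in genus-$g$ graphs. It needs no embedding and no bound on the degree. The main idea is to replace the all-pairs flow of earlier arguments by a hierarchy of flows, which avoids the flow--cut gap.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple graph with $n\ge2$ vertices and maximum degree $\Delta$. A \defn{separator} of $G$ is a set of vertices whose removal leaves no component with more than $\frac23n$ vertices. Separators of size $\OO(\sqrt n)$ exist in planar graphs~\cite{LT79}, and separators of size $\OO(\sqrt{gn})$ exist in graphs of genus $g\geq1$~\cite{GHT84}. For $K_h$-minor-free graphs, Alon, Seymour, and Thomas~\cite{AST90} proved the bound $\OO(h^{3/2}\sqrt n)$ and conjectured $\OO(h\sqrt n)$.

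Spalding-Jamieson~\cite{SJ25} showed that a single polynomial-time algorithm, reweighted spectral partitioning, comes within logarithmic factors of the optimal size in all of these classes. Logarithms are lost twice: in bounding the value of a semidefinite program, and in rounding its solution. Kolbe and Spalding-Jamieson~\cite{KS26} removed the first loss for genus-$g$ graphs. For minor-free graphs they reduced it to a factor of $\log^2h$ in the value of the program, and left open whether this factor is needed.

Separately, Le~\cite{Le26} obtained separators of size $\OO(h\sqrt{n\log h})$. The conjecture of Alon, Seymour, and Thomas was then proved by Conroy, Le, and Spalding-Jamieson~\cite{CLS26} and independently by Lin~\cite{Lin26}. Both results are stated as existence theorems, and the procedure of~\cite{CLS26}, as presented, does not run in polynomial time. They do not determine the value of the semidefinite program either, since Cheeger-style inequalities turn them only into the bound $\OO(h/\sqrt n)$. Table~\ref{tab:history} summarizes this history.

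\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\hline
\textbf{Reference}&\textbf{Separator size, $\OO(\cdot)$}&\textbf{$n\cdot{}$SDP value, $\OO(\cdot)$}&\textbf{Notes}\\
\hline
\multicolumn{4}{c}{\textbf{$K_h$-minor-free graphs}}\\
\cite{AST90}&$h^{3/2}\sqrt n$&&\\
\cite{SJ25}&$\min\{\log h,\sqrt{\log\Delta}\}\,h\log h\log\log h\sqrt n$&$(h\log h\log\log h)^2$&\\
\cite{Le26}&$h\sqrt{n\log h}$&&\\
\cite{KS26}&$\min\{\log h,\sqrt{\log\Delta}\}\,h\log h\sqrt n$&$h^2\log^2h$&\\
\cite{CLS26,Lin26}&$h\sqrt n$&&Existence\\
\textbf{This paper}&$h\sqrt n$&$h^2$&Polynomial time\\
\hline
\multicolumn{4}{c}{\textbf{Genus-$g$ graphs}}\\
\cite{GHT84}&$\sqrt{gn}$&&Needs embedding\\
\cite{SJ25}&$\min\{\log^2g,\log\Delta\}\sqrt{gn}$&$g\min\{\log^2g,\log\Delta\}$&\\
\cite{KS26}&$\min\{\log g,\sqrt{\log\Delta}\}\sqrt{gn}$&$g$&\\
\textbf{This paper}&$\sqrt{gn}$&$g$&Polynomial time\\
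\hline
\end{tabular}
\caption{Bounds on separators and on the semidefinite program.}
\label{tab:history}
\end{table}

We remove both losses in both classes.

\begin{theorem}[Informal main theorem]\label{thm:informal}
A deterministic polynomial-time algorithm, given only the graph, finds a separator of size
\begin{itemize}
\item $\OO(h\sqrt n)$ if the graph is $K_h$-minor-free;
\item $\OO(\sqrt{gn})$ if the graph has genus at most $g$, where $g\ge1$.
\end{itemize}
It also finds a one-dimensional solution to the semidefinite program with value $\OO(h^2/n)$ or $\OO(g/n)$, respectively.
\end{theorem}

By Euler's formula, a genus-$g$ graph excludes $K_h$ as a minor for some $h=\OO(\sqrt g)$. We therefore treat only minor-free graphs. Throughout, $h\geq3$, logarithms have base $2$, and $a\lesssim b$ means $a=\OO(b)$.

\subsection{The SDP Relaxation and Vertex Weights}

As in~\cite{SJ25}, let
\[
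\gamma^{(d)}(G):=\min\frac{\sum_vy(v)}{\sum_v\|f(v)\|^2},
\]
where the minimum is over $y:V\to\RR_{\ge0}$ and nonzero $f:V\to\RR^d$ with $\sum_vf(v)=0$ and $\|f(u)-f(v)\|^2\le y(u)+y(v)$ for all $uv\in E$. All norms are Euclidean. The semidefinite program is $\gamma^{(n)}(G)$, and $\gamma^{(n)}(G)\le\gamma^{(1)}(G)$.

We construct one-dimensional solutions directly, as distance functions.

\begin{definition}
A \defn{weight} is a function $\omega:V\to\RR_{\ge0}$, and its \defn{cost} is $\|\omega\|^2$. For a path $P$, let $\omega(P):=\sum_{v\in P}\omega(v)$. Let $d_\omega(u,u):=0$, and for $u\ne v$ let $d_\omega(u,v)$ be the least weight of a $u$--$v$ path. The weight \defn{splits} $A$ from $B$ if $d_\omega(a,b)\ge1$ for all $a\in A$ and $b\in B$.
\end{definition}

The function $d_\omega$ satisfies the triangle inequality, and it may take the values $0$ and $\infty$. The pointwise maximum of several weights costs at most the sum of their costs. The least cost of a split is the reciprocal of the vertex extremal length~\cite{Sch93}.

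\subsection{Main Result}

\begin{theorem}[Main theorem, formal version of Theorem~\ref{thm:informal}]\label{thm:main}
There are deterministic polynomial-time algorithms which, given a $K_h$-minor-free graph $G$ but not the value of $h$, compute the following.
\begin{enumerate}
\item For any given $U\subseteq V$ with $|U|\ge2$: sets $A,B\subseteq U$ of size at least $|U|/320$, and a weight of cost $\OO(h^2)$ that splits $A$ from $B$.
\item A feasible solution to $\gamma^{(1)}(G)$ of value $\OO(h^2/n)$.
\item A separator of size $\OO(h\sqrt n)$.
\end{enumerate}
\end{theorem}

These bounds are optimal. A cubic expander has $\gamma^{(n)}\gtrsim1$ and no separator of size $o(n)$, and it has too few edges to contain a $K_h$ minor for some $h=\OO(\sqrt n)$. See~\cite{GHT84,KS26} for examples with $n$ much larger than $h^2$.

Our constants and running time are large, so the algorithm is not a practical replacement for that of~\cite{SJ25}. We do not address the geometric classes in that paper, or its result for classes given only by a separator bound.

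\subsection{Robustness}

In~\cite{SJ25}, graphs that enter a class after $r$ merges of vertex pairs incur a factor of $r$ in the bound on $\gamma^{(1)}$. Such a graph also becomes a subgraph of a member of the class after deleting at most $2r$ vertices. The following corollary therefore makes the dependence on $r$ additive.

\begin{corollary}\label{cor:robust}
Suppose that deleting at most $r$ vertices makes $G$ $K_h$-minor-free, and that $\Delta\geq2$. Then $\gamma^{(1)}(G)\lesssim(h^2+r)/n$. Consequently, the algorithm of~\cite{SJ25} returns a separator of size $\OO\big(\sqrt{(h^2+r)\,n\log\Delta}\big)$ with high probability.
\end{corollary}

\subsection{Additional Results}

For edge weights $w\ge0$, let $L_w$ be the weighted Laplacian, and let $\lambda_k(L_w)$ be its $k$th smallest eigenvalue. The \defn{$k$th reweighted eigenvalue} $\lambda_k^*(G)$ is the maximum of $\lambda_k(L_w)$ over all $w$ with $\sum_{e\ni v}w_e\le1$ for every $v$~\cite{KLT22}. By duality, $\lambda_2^*(G)=\gamma^{(n)}(G)$~\cite{Roc05}. Taking $w=1/\Delta$ shows that the ordinary Laplacian $L_G$ satisfies $\lambda_k(L_G)\le\Delta\lambda_k^*(G)$.

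\begin{theorem}\label{thm:eigen}
If $G$ is $K_h$-minor-free and $2\le k\le n$, then
\[
\lambda_k^*(G)\lesssim\frac{h^2k}{n}\qquad\text{and}\qquad\lambda_k(L_G)\lesssim\frac{\Delta h^2k}{n}.
\]
\end{theorem}

Spielman and Teng~\cite{ST07} conjectured that $\lambda_2(L_G)\lesssim\Delta h^c/n$ for some constant $c$. Biswal, Lee, and Rao~\cite{BLR10} proved this, and Kelner, Lee, Price, and Teng~\cite{KLPT11} extended their bound to all $k$. Kolbe and Spalding-Jamieson~\cite{KS26} proved Theorem~\ref{thm:eigen} with an extra factor of $\log^2h$, and showed that the bound without it would be optimal. Theorem~\ref{thm:eigen} settles their question of whether one can take $c=2$.

\section{Technical Ideas}

The bounds of~\cite{BLR10,SJ25,KS26} rest on one dichotomy. Either some weight makes the average distance large, or some all-pairs flow has small $\ell_2$-congestion and yields a clique minor. In the first case the metric is embedded into the line by padded decompositions~\cite{CF25}, at a loss of $\log h$. This loss is inherent in using only an all-pairs flow, whose paths in a cubic expander have logarithmic length. We keep the duality between weights and flows, but use many flows at once. The hitting walks of~\cite{CLS26,Lin26} play no role in the proof.

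\subsection{Clique Minors from Routings}

A \defn{flow} $\varphi$ assigns a nonnegative amount to each directed path, where a single vertex counts as a path. Its \defn{load} is $\ld(v):=\sum_{P\ni v}\varphi(P)$, so $\langle\ld,\omega\rangle=\sum_P\varphi(P)\omega(P)$. We write $\varphi(x,y)$ for the total amount on paths from $x$ to $y$.

\begin{definition}\label{def:routing}
Let $Y\subseteq V$, $M:=|Y|$, and $L:=\lfloor(\log M)/30\rfloor$. Put $s_j:=8^{4j}$ for $1\le j<L$ and $s_L:=M$. A \defn{$j$-routing} of $Y$ is a flow $\varphi$ on paths with both ends in $Y$ such that the matrix $(\varphi(x,y))_{x,y\in Y}$ has
\begin{itemize}
\item all row and column sums at most $1$,
\item all entries at most $1/s_j$, and
\item total sum at least $(1-2^{-j})M$.
\end{itemize}
The routing is \defn{light} if $\|\ld\|^2\le4^jM$.
\end{definition}

For small $j$, a light routing has low congestion but only needs to reach a few destinations from each vertex. The $L$-routing is nearly an all-pairs flow, but its congestion may be much larger.

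\begin{proposition}\label{prop:minor}
For every sufficiently large integer $k_0$ there is a constant $C_0$ with the following property. If $|Y|\ge C_0h^2$ and $Y$ has a light $j$-routing for every $j$ with $k_0\le j\le L$, then $G$ has a $K_h$ minor.
\end{proposition}

We build the branch sets from a random forest. Its $j$th level consists of about $M/8^j$ paths sampled from the $j$-routing, so congested paths are used rarely. When two paths cross, we give up the one on the lower level. Sampling paths and counting their crossings goes back to~\cite{BLR10}. Allowing harmless intersections between certain paths follows the almost-embeddings of Korhonen and Lokshtanov~\cite{KL24}. The remaining non-adjacent pairs of branch sets are joined in stages by fewer and larger connectors, adapting an idea of Fountoulakis, K\"uhn, and Osthus~\cite{FKO09} for random regular graphs.

\subsection{Splits from Missing Routings}

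If some light routing does not exist, duality gives a weight under which many balls are small. The factor $4^j$ in Definition~\ref{def:routing} leaves enough room for ordinary ball growing, as in~\cite{LR99}, to produce a cheap split. Fix $\kappa:=10^{-7}$.

\begin{proposition}\label{prop:terminals}
There is a constant $C_1\geq 1$ with the following property. If $G$ is $K_h$-minor-free and $T\subseteq V$ has size $m\ge C_1h^2$, then there are sets $A,B\subseteq T$ of size at least $m/8$ that are split by a weight of cost at most $\kappa m$.
\end{proposition}

\subsection{Choosing the Terminals}

Proposition~\ref{prop:terminals} gives cost $\OO(h^2)$ only when $|T|=\Theta(h^2)$. For a larger set $U$, we grow a path until a constant fraction of $U$ can just be routed to it cheaply. We then contract its segments to $\Theta(h^2)$ terminals, split the terminals, and pull the split back to $U$. The path comes from the standard argument of Gy\'arf\'as~\cite{Gya87}. Reed and Wood~\cite{RW12} make a related use of segments of a path that meets a bramble.

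\section{Clique Minors from Routings}\label{sec:minor}

In this section we prove Proposition~\ref{prop:minor}. Let $\varphi_j$ be the light $j$-routing. By Cauchy--Schwarz,
\begin{equation}\label{eq:cross}
\langle\ld_i,\ld_j\rangle\le2^{i+j}M.
\end{equation}
We assume that $k_0$ is large and that $M$ is large in terms of $k_0$. Constants hidden by $\lesssim$ depend on neither.

\subsection{The Random Forest}

For each \defn{stage} $k\in\{k_0,\dots,L-1\}$, independently create the following objects.
\begin{itemize}
\item For each $j\in\{k+1,\dots,L\}$ and $y\in Y$, a \defn{node} of \defn{level} $j$ located at $y$ exists independently with probability $8^{-j}$.
\item There are $n_k:=\lfloor M/64^k\rfloor$ \defn{connectors}, located at independent uniform points of $Y$. Each connector has $8^k$ \defn{rays}, which have level $k$ and share its location. Distinct rays of one connector are \defn{siblings}.
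\end{itemize}
An \defn{item} is a ray or a node of level less than $L$. Consider an item of level $j$ located at $x$. Let $N$ be the set of locations of the level-$(j+1)$ nodes of its stage, and let
\[
Z:=8^{j+1}\sum_{y\in N}\varphi_j(x,y).
\]
The item picks each path $P$ from $x$ to $N$ with probability $8^{j+1}\varphi_j(P)/\max\{1,Z\}$, and picks nothing with the remaining probability $(1-Z)^+$. The node at the end of the picked path is its \defn{parent}. Given the nodes and connectors, all these choices are independent.

The parent relation defines a forest. The \defn{chain} of a ray consists of the ray and its ancestors. If the chain reaches level $L$, its last node is the \defn{top} of the ray.

All our estimates come from one bound. A \defn{pattern} prescribes paths for some distinct potential items, and may require some further nodes to exist. Let $W$ be the set of nodes occurring in the pattern, including parents. For $w\in W$, let $j(w)$ be its level and $c(w)$ its number of children in the pattern. Given the locations of the connectors, the pattern occurs with probability at most
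\begin{equation}\label{eq:pattern}
\prod_{\text{prescribed }P}\varphi_{j(P)}(P)\cdot\prod_{w\in W}8^{(c(w)-1)j(w)},
\end{equation}
where $j(P)$ is the level of the item picking $P$. Indeed, each $w$ exists with probability $8^{-j(w)}$, and each child of $w$ then picks its path $P$ with probability at most $8^{j(w)}\varphi_{j(P)}(P)$. The bound~\eqref{eq:pattern} is multiplicative over patterns with no common item or node.

Along a single chain, every node has $c(w)=1$. Sum~\eqref{eq:pattern} over the uniform location of the ray and the lower paths of its chain. Since column sums are at most $1$, we get
\begin{equation}\label{eq:marginal}
\begin{aligned}
\Pr[\text{the chain has a level-$j$ member located at }x]&\le1/M,\\
\Pr[\text{the chain has a level-$j$ member that picks }P]&\le\varphi_j(P)/M.
\end{aligned}
\end{equation}

Two distinct rays of stage $k$ \defn{merge at level $j$} if the lowest common node of their chains has level $j$. Regard the routings as matrices, and let $\Pi_j:=\varphi_k\varphi_{k+1}\cdots\varphi_{j-1}$ and $T_j:=\Pi_j\Pi_j^{\mathsf T}$. Then $T_j$ has row sums at most $1$ and entries at most $1/s_{j-1}$. The common node has two children in the pattern, so for rays located at $x$ and $x'$,
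\begin{equation}\label{eq:merge}
\Pr[\text{they merge at level }j]\le8^jT_j(x,x').
\end{equation}

\subsection{Most Rays Are Clean}

A ray $\rho$ is \defn{clean} if none of the following occurs.
\begin{enumerate}
\item[(B1)] It has no top.
\item[(B2)] The path of a level-$j$ item on its chain meets the path of an item of level at least $j$, of any stage, that lies in a different tree and is not a sibling of $\rho$.
\item[(B3)] A sibling of $\rho$ has the same top.
\item[(B4)] There are a sibling $\rho'$ of $\rho$ and rays $\sigma,\sigma'$ of one other connector such that $\operatorname{top}(\rho)=\operatorname{top}(\sigma)\ne\operatorname{top}(\rho')=\operatorname{top}(\sigma')$.
\item[(B5)] At least $64^L$ rays of other connectors have the same top as $\rho$.
\end{enumerate}

\begin{lemma}\label{lem:clean}
A ray of stage $k$ fails to be clean with probability $\OO(k2^{-k})$.
\end{lemma}

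\begin{proof}
(B1) The event that the chain reaches $x$ at level $j$ is independent of the nodes of level $j+1$. For an item at $x$, we have $\EX Z=\sum_y\varphi_j(x,y)\le1$ and
\[
\operatorname{Var}Z\le8^{j+1}\sum_y\varphi_j(x,y)^2\le8^{j+1}/s_j\le4^{-j}.
\]
So it picks nothing with probability at most $1-\EX Z+2^{-j}$. By~\eqref{eq:marginal} and the total sum of $\varphi_j$, the chain stops at level $j$ with probability at most $2\cdot2^{-j}$. Sum over $j\ge k$.

(B2) Suppose the other item has level $i\ge j$. Neither it nor its parent lies on the chain of $\rho$, so the two patterns are disjoint. If it is a ray, its location is independent of that of $\rho$. Sum its factor in~\eqref{eq:pattern} over all level-$i$ items of one stage and all paths through a vertex $v$. For nodes the result is $8^{-i}\ld_i(v)$. For rays it is at most $n_i8^i\ld_i(v)/M\le8^{-i}\ld_i(v)$. At most $i$ stages have items of level $i$. By~\eqref{eq:marginal} and~\eqref{eq:cross}, the probability of (B2) is at most
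\[
\sum_{j\ge k}\sum_{i\ge j}i\,8^{-i}\frac{\langle\ld_i,\ld_j\rangle}{M}\le\sum_{j\ge k}2^j\sum_{i\ge j}i\,4^{-i}\lesssim k2^{-k}.
\]

(B3) By~\eqref{eq:merge}, the probability is at most $8^k\sum_{j>k}8^j/s_{j-1}\lesssim8^{-2k}$.

(B4) There are at most $n_k8^{3k}\le8^kM$ choices of $\rho',\sigma,\sigma'$. Suppose $\rho,\sigma$ merge at level $i$ and $\rho',\sigma'$ merge at level $j$. The two patterns lie in different trees, so this has probability at most
\[
\frac{8^{i+j}}{M^2}\sum_{x,x'}T_i(x,x')T_j(x,x')\le\frac{8^{i+j}}{M\,s_{\max\{i,j\}-1}}.
\]
Summing over $i,j>k$ and all choices gives $\OO(8^{-k})$.

(B5) By~\eqref{eq:merge}, a ray of another connector has the same top with probability at most $\sum_{j\le L}8^j/M\le2\cdot8^L/M$. There are at most $M$ such rays, so Markov's inequality bounds the probability of (B5) by $2\cdot8^{-L}$.
\end{proof}

Later we will link the tops using $\varphi_L$, and we bound the resulting damage in advance. For $y\in Y$, let $b_y$ be the load of the part of $\varphi_L$ that starts at $y$, and let $e_y:=1-\sum_x\varphi_L(y,x)$. Then $\sum_yb_y=\ld_L$ and $\sum_ye_y\le2^{-L}M$. Suppose a ray $\rho$ has top $w$, located at $y$, and let $C_\rho$ be the union of the paths on its chain. Define
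\[
\operatorname{risk}(\rho):=e_y+\sum_{w'\ne w}\langle\mathbf 1_{C_\rho}+b_y,\;b_{y(w')}\rangle,
\]
where $w'$ ranges over the level-$L$ nodes of all stages and $y(w')$ is the location of $w'$. A ray with no top has risk $0$. Adding $w'$ to the pattern of the chain multiplies~\eqref{eq:pattern} by $8^{-L}$. Hence
\[
\EX\operatorname{risk}(\rho)\le2^{-L}+L8^{-L}\sum_{j=k}^{L}\frac{\langle\ld_j,\ld_L\rangle}{M}\le3L2^{-L}.
\]

There are at most $M$ rays in all, so with probability at least $\frac12$ their total risk is at most $6L2^{-L}M$. By Lemma~\ref{lem:clean} and Markov's inequality, the probability that in some stage more than a quarter of the rays are not clean is $\OO(\sum_{k\ge k_0}k2^{-k})<\frac12$. We fix an outcome with total risk at most $6L2^{-L}M$ and at least three quarters of the rays clean in every stage.

In stage $k$, at least $n_k/2\ge M/(4\cdot64^k)$ connectors have at least $8^k/2$ clean rays. From each of these we retain $\ell_k$ clean rays, where $\ell_{k_0}:=2$ and $\ell_k:=8^k/2$ for $k>k_0$. Let $H_k$ be the hypergraph with one edge for each such connector, consisting of the tops of its retained rays. By (B3)--(B5), its edges have size $\ell_k$, any two share at most one vertex, and its maximum degree is at most $64^L$. Different stages have disjoint vertex sets.

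\subsection{Colouring the Tops}

\begin{lemma}\label{lem:colour}
Let $H$ be a hypergraph with $N$ edges of size $\ell\ge2$, any two sharing at most one vertex, and with maximum degree at most $K$. Let $t\ge2K\ell$, and let $Q$ be a graph on $[t]$ with maximum degree at most $D$. Put
\[
\lambda:=\frac{N\ell(\ell-1)}{t^2},\qquad\beta:=(\ell-2)\Big(\frac{2D}{t}+\frac{\ell|E(Q)|}{t^2}\Big).
\]
Then $V(H)$ can be coloured by $[t]$ so that all but at most $(8/\lambda+2\beta)|E(Q)|$ edges $ab$ of $Q$ are assigned distinct edges of $H$, each containing vertices coloured $a$ and $b$.
\end{lemma}

\begin{proof}
Colour uniformly and independently, and fix $ab\in E(Q)$. Let $X$ count the triples $(e,u,v)$ in which $e\in E(H)$ and $u,v\in e$ have colours $a,b$, respectively. Then $\EX X=\lambda$. Two distinct triples are positively correlated only if they have the same $u$ or the same $v$, and they cannot have both. Each triple has at most $2K\ell$ such partners, each with joint probability at most $t^{-3}$. Thus $\operatorname{Var}X\le\lambda+2K\ell\lambda/t\le2\lambda$, and $\Pr[X\le\lambda/2]\le8/\lambda$.

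Call a counted triple \emph{spoiled} if the colours of some other pair in $e$ form an edge of $Q$. Given the colours of $u$ and $v$, this has probability at most $\beta$. So at least $\lambda/2$ triples are spoiled with probability at most $2\beta$.

With probability at least $1-8/\lambda-2\beta$ there is therefore an unspoiled triple, and we assign its edge $e$ to $ab$. This $e$ cannot be assigned to any other edge of $Q$. Now take a colouring that does at least as well as the expectation.
\end{proof}

Let $t:=\lfloor8^{-4k_0}\sqrt M\rfloor$, and let $Q_{k_0}$ be the complete graph on $[t]$. For $k=k_0,\dots,L-1$ in turn, we apply Lemma~\ref{lem:colour} to $H_k$ and $Q_k$, and let $Q_{k+1}$ consist of the unassigned edges. The lemma applies because $2\cdot64^L\ell_k\le8^{3L}\le M^{3/10}\le t$. We maintain
\begin{equation}\label{eq:invariant}
|E(Q_k)|\le8^{-4k}t^2\qquad(k>k_0).
\end{equation}

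In stage $k_0$ we have $\beta=0$ and $\lambda\ge8^{6k_0}/2$, which gives~\eqref{eq:invariant} for $k_0+1$.

In a stage $k>k_0$, we first \defn{discard} all colours whose degree in $Q_k$ exceeds $D:=64^{-k}t$, and delete their edges. By~\eqref{eq:invariant}, at most $2\cdot64^{-k}t$ colours are discarded. Now $\beta\le2\cdot8^{-k}$ and $\lambda\ge M/(32t^2)\ge8^{8k_0}/32$. Hence $8/\lambda+2\beta\le8^{-4}$, and~\eqref{eq:invariant} holds for $k+1$.

At the end, at least $t/2$ colours have not been discarded. All but at most $8^{-4L}t^2$ pairs $ab$ of them have their own connector, with two designated clean rays whose tops have colours $a$ and $b$. Colour any remaining level-$L$ nodes arbitrarily.

\subsection{Linking the Tops}

Choose an independent uniform \defn{root} $x_a\in Y$ for each colour $a$. Each level-$L$ node, say of colour $a$ and location $y$, independently picks a \defn{link}: it picks each path $P$ from $y$ to $x_a$ with probability $M\varphi_L(P)$. These probabilities sum to at most $1$, and otherwise the node has no link. Averaging over $x_a$, the link is missing with probability $e_y$ and contains $v$ with probability $b_y(v)$. Links of different colours are independent.

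A clean ray $\rho$ is \defn{lost} if its top has no link, or if a link of another colour meets $C_\rho$ or the link of its top. This has probability at most $\operatorname{risk}(\rho)$. Fix an outcome with at most $6L2^{-L}M$ lost rays.

Let $J$ be the graph on the undiscarded colours in which $ab$ is an edge if it has a connector and neither designated ray is lost. Call the designated rays of the edges of $J$ \defn{used}.

\begin{lemma}\label{lem:model}
After its isolated vertices are removed, $J$ is a minor of $G$.
\end{lemma}

\begin{proof}
For each used ray, take the paths on its chain and the link of its top, and give them the colour of the top. The paths of colour $a$ have a connected union, since they all lead to $x_a$.

Suppose two of these paths meet and have different colours. Neither is a link, because no used ray is lost. So they belong to items in different trees, of levels $j\le i$ say. The first item lies on the chain of a used ray $\rho$. Since (B2) does not occur for $\rho$, the second item is a sibling of $\rho$. Then $i$ is the level of $\rho$, so the first item is $\rho$ itself. Thus different colours meet only on the paths $P,P'$ of the two used rays of a connector.

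These two paths start at the same vertex. The last vertex of $P$ also starts the next path of the chain, or the link, so it is not on $P'$. Delete the initial part of $P$ through its last vertex on $P'$. What remains is nonempty, disjoint from $P'$, and adjacent to $P'$. No other path relies on $P$ to reach the root, since rays have no children. Doing this for every edge of $J$ gives the required branch sets.
\end{proof}

\begin{lemma}\label{lem:dense}
For large $N$, every $N$-vertex graph with at most $N^{39/20}$ non-adjacent pairs has a clique minor of order at least $N/300$.
\end{lemma}

\begin{proof}
At least $N/2$ vertices have at most $4N^{19/20}$ non-neighbours. Among them, choose $\lfloor N/120\rfloor$ disjoint sets of size $60$ uniformly at random. A given set fails to be a clique with probability $\OO(N^{-1/20})$. If two given sets have no edge between them, then the second lies among the non-neighbours of a fixed vertex of the first. This has probability $\OO(N^{-3})$. So with positive probability all pairs of sets are adjacent and at least half of the sets are cliques.
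\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
The graph $J$ has $N\ge t/2$ vertices. Its number of non-adjacent pairs is at most
\[
8^{-4L}t^2+6L2^{-L}M\lesssim M^{29/30}\log M.
\]
Since $\frac{29}{30}<\frac{39}{40}$, this is at most $N^{39/20}$ once $M$ is large in terms of $k_0$. By Lemmas~\ref{lem:model} and~\ref{lem:dense}, $G$ has a clique minor of order at least $t/600$. This is at least $h$ if $C_0$ is large enough.
\end{proof}

\section{Splits from Missing Routings}\label{sec:terminals}

In this section we prove Proposition~\ref{prop:terminals}. We begin with the usual ball-growing argument.

\begin{lemma}\label{lem:balls}
Let $Z\subseteq V$ and $1\le\sigma\le|Z|/8$. Suppose every open $d_\omega$-ball of radius $r$ centred in $Z$ contains at most $\sigma$ points of $Z$. Then $Z$ has two subsets of size at least $|Z|/8$ at distance at least $r/(\log\sigma+2)$.
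\end{lemma}

\begin{proof}
Let $q:=\lfloor\log\sigma\rfloor+1$ and $\eta:=r/(q+1)$. Pick a remaining point $x$ of $Z$, and let $a_i$ count the remaining points within distance $i\eta$ of $x$. Since $a_0\ge1$ and $a_q<2^q$, some $i<q$ has $a_{i+1}\le2a_i$. Keep the $a_i$ inner points as a cluster, remove all $a_{i+1}$ points, and repeat.

The clusters are at pairwise distance more than $\eta$ and cover at least half of $Z$. Each has at most $|Z|/8$ points. Some of them therefore have total size between $|Z|/8$ and $|Z|/4$, and the others form the second set.
\end{proof}

\begin{lemma}\label{lem:cut}
If $k_0$ is large enough, the following holds whenever $k_0\le j\le L$. If $Y$ has no light $j$-routing, then there are nonempty sets $A\subseteq A'\subseteq Y$ with $|A'|\le\min\{2|A|,M/2\}$, and a weight of cost at most $\kappa|A|$ that splits $A$ from $Y\setminus A'$.
\end{lemma}

\begin{proof}
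\emph{The dual weight.} We first find $\omega$ such that
\begin{equation}\label{eq:dual}
\|\omega\|^2\le M,\quad\text{and no $j$-routing uses only paths of weight less than }2^j.
\end{equation}
If there is no $j$-routing at all, take $\omega:=0$. Otherwise, let $p$ be the load of least norm among all $j$-routings, so $\|p\|^2>4^jM$. By convexity, $\langle\ld,p\rangle\ge\|p\|^2$ for every $j$-routing $\varphi$. Put $\omega:=2^jMp/\|p\|^2$. Then $\|\omega\|^2\le M$ and $\sum_P\varphi(P)\omega(P)\ge2^jM$. Since $\varphi$ has total amount at most $M$, this proves~\eqref{eq:dual}.

\emph{Two distant sets.} Next we find $A_0,B_0\subseteq Y$ with
\begin{equation}\label{eq:far}
|A_0|,|B_0|\ge2^{-j-3}M\qquad\text{and}\qquad d_\omega(A_0,B_0)\ge r:=\frac{2^j}{250j}.
\end{equation}

Suppose $j<L$. Let $\Gamma$ be an edge-maximal simple graph on $Y$ of maximum degree at most $s_j$ whose edges join points at distance less than $2^j$. Let $Z$ be its set of vertices of degree less than $s_j$. For each edge of $\Gamma$, send $1/s_j$ in both directions along a shortest path. This flow has total amount at least $M-|Z|$, and by~\eqref{eq:dual} it is not a $j$-routing. Hence $|Z|>2^{-j}M\ge8s_j$. By maximality, any two points of $Z$ at distance less than $2^j$ are adjacent in $\Gamma$. So Lemma~\ref{lem:balls} applies with radius $2^j$ and $\sigma=s_j$, and gives~\eqref{eq:far}.

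Suppose $j=L$. If every open ball of radius $2^j/4$ centred in $Y$ has at most $M/8$ points of $Y$, then Lemma~\ref{lem:balls} gives~\eqref{eq:far}, because $\log M<30(j+1)$. Otherwise, let $A_0$ be the points of $Y$ in a ball that has more, and let $x$ be its centre. Put $B_0:=\{y\in Y:d_\omega(x,y)\ge2^j/2\}$, so $d_\omega(A_0,B_0)\ge2^j/4$. Send $1/M$ along a shortest path between every ordered pair of distinct points of $Y\setminus B_0$. This flow has total amount at least $M-2|B_0|-1$, and by~\eqref{eq:dual} it is not a $j$-routing. Hence $2|B_0|+1>2^{-j}M$, and~\eqref{eq:far} holds again.

\emph{The split.} The neighbourhoods of radius $r/3$ of $A_0$ and $B_0$ are disjoint. By symmetry, assume that the first contains at most $M/2$ points of $Y$. Let $q:=j+2$, $\eta:=r/(3q)$, and $N_i:=\{y\in Y:d_\omega(y,A_0)\le i\eta\}$. Then $|N_q|\le M/2\le2^q|N_0|$, so some $i<q$ has $|N_{i+1}|\le2|N_i|$. Take $A:=N_i$ and $A':=N_{i+1}$. The weight $\omega/\eta$ splits $A$ from $Y\setminus A'$. For large $j$, its cost is at most
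\[
\big(750j(j+2)\big)^24^{-j}M\le\kappa2^{-j-3}M\le\kappa|A|.\qedhere
\]
\end{proof}

From now on, fix $k_0$ large enough for both Proposition~\ref{prop:minor} and Lemma~\ref{lem:cut}.

\begin{proof}[Proof of Proposition~\ref{prop:terminals}]
Let $C_1:=\max\{1,2C_0\}$, and start with $Y:=T$. While $|Y|>3m/4$, Proposition~\ref{prop:minor} shows that some light routing of $Y$ does not exist. Apply Lemma~\ref{lem:cut}, record the set $A$ and the weight, and replace $Y$ by $Y\setminus A'$.

At the end, $3m/8<|Y|\le3m/4$. The recorded sets are disjoint and contain at least half of the removed points, so their union has size at least $m/8$. The pointwise maximum of the recorded weights splits this union from the final set $Y$, and it costs at most $\kappa m$.
\end{proof}

\section{Choosing the Terminals}\label{sec:general}

In this section we construct the split in part~1 of Theorem~\ref{thm:main}. Its running time is treated in Section~\ref{sec:algorithm}. Let $\Lambda\ge10C_1h^2$ be an integer. We will find a split of cost at most $12\Lambda$.

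If $|U|<12\Lambda$, divide $U$ into nearly equal parts $A$ and $B$, and use the indicator function of $A$ as the weight. So assume $|U|\ge12\Lambda$.

\subsection{Routing to a Path}

Call a component \defn{heavy} if it contains more than half of $U$. There is a path $X^*$, possibly empty, such that $G-X^*$ has no heavy component. To construct it, start at any vertex of the heavy component of $G$, if there is one. While the graph minus the current path has a heavy component, extend the path into that component. This is always possible: the new heavy component is a component of the previous one minus the vertex just added, so it contains a neighbour of that vertex.

For an initial segment $X$ of $X^*$, consider flows on paths that start in $U$ and meet $X$ exactly in their last vertex. Allow at most $1/|U|$ to start at each $u\in U$. Among these flows, fix one that maximizes
\begin{equation}\label{eq:qp}
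\sum_P\varphi(P)-\frac\Lambda2\|\ld\|^2.
\end{equation}
Call $X$ \defn{absorbing} if this flow has total amount at least $\frac14$. The empty segment is not absorbing.

\begin{lemma}\label{lem:absorb}
The maximizer satisfies $\|\ld\|^2\le1/\Lambda$, and $\ld(v)\le1/\Lambda$ for every $v$. If $X$ is not absorbing, then a weight of cost at most $\Lambda$ splits $X$ from a set $W\subseteq U$ with $|W|\ge2|U|/3$.
\end{lemma}

\begin{proof}
Let $\omega:=\Lambda\ld$. The derivative of~\eqref{eq:qp} in $\varphi(P)$ is $1-\omega(P)$. Hence $\omega(P)\le1$ whenever $\varphi(P)>0$. It follows that $\omega\le1$ everywhere and $\|\omega\|^2=\Lambda\sum_P\varphi(P)\omega(P)\le\Lambda$.

If less than $1/|U|$ starts at $u\in U$, then optimality also shows that every path from $u$ to $X$ has weight at least $1$. When $X$ is not absorbing, there are more than $3|U|/4$ such vertices $u$. Those in $X$ have $\omega(u)\ge1$, so there are at most $\Lambda\le|U|/12$ of them. The others form $W$.
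\end{proof}

Suppose first that $X^*$ is not absorbing. Partition the set $W$ of Lemma~\ref{lem:absorb} by the components of $G-X^*$. Each part has size at most $|U|/2$. Add parts to $A$ in decreasing order of size until $|A|\ge|U|/6$. Then $|A|\le|U|/2$, so $B:=W\setminus A$ also has size at least $|U|/6$. Every $A$--$B$ path meets $X^*$, so the weight of Lemma~\ref{lem:absorb} splits $A$ from $B$, and we are done.

Otherwise, let $X$ be the shortest absorbing initial segment, $\varphi$ its flow, and $x$ its last vertex. Apply Lemma~\ref{lem:absorb} to $X-x$, raise the weight of $x$ to $1$, and remove $x$ from $W$. We obtain a weight $\omega_0$ and a set $W_0\subseteq U$ with
\begin{equation}\label{eq:cutoff}
\|\omega_0\|^2\le\Lambda+1,\qquad|W_0|\ge|U|/2,\qquad d_{\omega_0}(W_0,X)\ge1.
\end{equation}

\subsection{Contracting and Pulling Back}

At most $1/\Lambda$ of $\varphi$ ends at any one vertex. Cut $X$ greedily into consecutive segments that each receive an amount in $[1/\Lambda,2/\Lambda)$, with a remainder that receives less than $1/\Lambda$. The number $m$ of segments satisfies
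\[
\Lambda/10\le(\Lambda/4-1)/2\le m\le\Lambda.
\]
Contract each segment to one vertex. This gives a $K_h$-minor-free graph $G'$ with a set $T$ of $m$ terminals. By Proposition~\ref{prop:terminals}, there are sets $T_1,T_2\subseteq T$ of size at least $m/8$ that are split in $G'$ by a weight $\omega'$ of cost at most $\kappa\Lambda$.

The paths of $\varphi$ that end in the segments form a flow in $G'$. Each terminal has load less than $2/\Lambda$, so the squared norm of the load is at most $1/\Lambda+4m/\Lambda^2\le5/\Lambda$. By Cauchy--Schwarz, the total amount on paths with $\omega'(P)>\frac14$ is at most $4\sqrt{5\kappa}<1/160$. On the other hand, each $T_i$ receives at least $m/(8\Lambda)\ge1/80$.

Let $U_i\subseteq U$ be the set of starting vertices of flow paths that end in $T_i$ and have $\omega'(P)\le\frac14$. Then $|U_i|\ge|U|/160$. By the triangle inequality, the images of $U_1$ and $U_2$ in $G'$ are at distance at least $\frac12$. In particular, $U_1$ and $U_2$ are disjoint, and every $U_1$--$U_2$ path in $G-X$ has $\omega'$-weight at least $\frac12$.

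Let $U_1':=\{u\in U_1:d_{\omega_0}(u,X)\ge\frac12\}$. There are two cases.
\begin{itemize}
\item If $|U_1'|<|U_1|/2$, then by~\eqref{eq:cutoff} the weight $2\omega_0$ splits $U_1\setminus U_1'$ from $W_0$.
\item If $|U_1'|\ge|U_1|/2$, regard $\omega'$ as a weight on $G$ that vanishes on $X$. A path from $U_1'$ to $U_2$ has $\omega'$-weight at least $\frac12$ if it avoids $X$, and $\omega_0$-weight at least $\frac12$ if it meets $X$. So $2\max\{\omega_0,\omega'\}$ splits $U_1'$ from $U_2$.
\end{itemize}
In both cases the two sets have size at least $|U|/320$, and the cost is at most $4(\Lambda+1+\kappa\Lambda)\le12\Lambda$. This completes the construction.

\section{Separators, Robustness, and Eigenvalues}\label{sec:consequences}

\begin{proof}[Proof of parts 2 and 3 of Theorem~\ref{thm:main}]
Apply part~1 with $U=V$, and let $f(v):=\min\{1,d_\omega(v,A)\}$. Then $f=0$ on $A$, $f=1$ on $B$, and
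\[
|f(u)-f(v)|\le\omega(u)+\omega(v)\qquad\text{for all }uv\in E.
\]
If $\mu$ is the mean of $f$, then $f-\mu$ and $y:=2\omega^2$ are feasible for $\gamma^{(1)}(G)$. Also $\|f-\mu\|^2\ge\frac n{320}(\mu^2+(1-\mu)^2)\ge\frac n{640}$. This proves part~2.

For $\theta\in(0,1)$, let $S_\theta:=\{v:|f(v)-\theta|\le\omega(v)\}$. Every edge $uv$ with $f(u)\le\theta\le f(v)$ has an end in $S_\theta$, so $S_\theta$ meets every $A$--$B$ path. The average of $|S_\theta|$ is at most
\[
2\sum_v\omega(v)\le2\sqrt n\,\|\omega\|\lesssim h\sqrt n,
\]
and the best $\theta$ can be found by a sweep. Each component of $G-S_\theta$ misses $A$ or $B$, so it has at most $\frac{319}{320}n$ vertices. Repeating this on the largest component a constant number of times proves part~3.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:robust}]
Let $R$ be the deleted set. Apply part~1 of Theorem~\ref{thm:main}, with $U=V$, to the graph obtained by removing all edges incident to $R$. Then raise the weight of each vertex of $R$ to at least $1$. This gives a split in $G$ of cost $\OO(h^2+r)$, and the bound on $\gamma^{(1)}$ follows as above. The same bound holds for every induced subgraph, with its own number of vertices $n'$ in place of $n$.

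The algorithmic Cheeger inequality of~\cite{SJ25} finds, with high probability, a nonempty set $S$ of size at most $n'/2$ with $\OO\big(|S|\sqrt{\gamma^{(n')}\log\Delta}\big)$ outside neighbours. Remove $S$ and these neighbours, and repeat until at most $2n/3$ vertices remain. The removed neighbours form a separator of the stated size.
\end{proof}

For higher eigenvalues we split recursively, in the manner of Frederickson's divisions of planar graphs~\cite{Fre87}. Larger sets get thinner buffers, so that few vertices are wasted.

\begin{proof}[Proof of Theorem~\ref{thm:eigen}]
Since $\lambda_k^*(G)\le2$, we may assume $r:=n/(4k)\ge1$. Let $\tau:=320/319$, and let $K$ be a large constant.

Start with the family $\{V\}$, and process any member $U$ with $|U|>r$ as follows. Take $A,B,\omega$ from part~1 of Theorem~\ref{thm:main}, and put $f:=d_\omega(\cdot,A)$ and $q:=\lceil K(|U|/r)^{1/4}\rceil$. For some $i\in\{0,\dots,q-1\}$, at most $|U|/q$ vertices of $U$ have $i/q<f(v)<(i+1)/q$. Drop these vertices, and replace $U$ by
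\[
\{v\in U:f(v)\le i/q\}\supseteq A\qquad\text{and}\qquad\{v\in U:f(v)\ge(i+1)/q\}\supseteq B.
\]
Both new sets have size between $|U|/320$ and $|U|/\tau$. Record the weight $q\omega$, which splits them.

For each $a\ge0$, the processed sets with size in $(r\tau^a,r\tau^{a+1}]$ are pairwise disjoint, so there are at most $n/(r\tau^a)$ of them. At most $\sum_an/(K\tau^{a/4})\le n/2$ vertices are therefore dropped. The pointwise maximum $\Omega$ of the recorded weights satisfies
\[
\|\Omega\|^2\lesssim\sum_{a\ge0}\frac n{r\tau^a}\cdot\tau^{a/2}h^2\lesssim kh^2.
\]
The final sets $U_i$ have sizes in $(r/320,r]$, so there are at least $2k$ of them. Any two are split by $\Omega$.

The functions $f_i:=\max\{0,1-2d_\Omega(\cdot,U_i)\}$ have disjoint supports, and $\|f_i\|^2\ge r/320$. Each edge $uv$ meets at most two supports, and $(f_i(u)-f_i(v))^2\le8(\Omega(u)^2+\Omega(v)^2)$. So for edge weights with $\sum_{e\ni v}w_e\le1$,
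\[
\sum_if_i^{\mathsf T}L_wf_i\le16\|\Omega\|^2\lesssim kh^2.
\]
Hence $k$ of the functions have Rayleigh quotient $\OO(h^2/r)$. Again because each edge meets at most two supports, every function in their span has Rayleigh quotient at most twice the largest of these. The Courant--Fischer theorem gives $\lambda_k(L_w)\lesssim h^2k/n$.
\end{proof}

\section{Algorithmic Details}\label{sec:algorithm}

It remains to show that part~1 of Theorem~\ref{thm:main} can be carried out in deterministic polynomial time without knowing $h$. The random construction of Section~\ref{sec:minor} is used only in the analysis and is never executed.

\paragraph{The convex programs.}
We must maximize~\eqref{eq:qp} for each initial segment of $X^*$, and minimize $\|\ld\|^2$ over $j$-routings. Write both problems with arc-flow variables. The first has one commodity and no arcs leaving $X$. The second has one commodity for each ordered pair in $Y$. The load of a vertex is the amount entering it plus the amount starting there.

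These are convex quadratic programs of polynomial size with rational data. Such programs can be tested for feasibility and solved exactly in polynomial time~\cite{KTK80}. Removing a cycle improves the objective, so each commodity of an optimal solution is acyclic and decomposes into polynomially many paths.

The other steps are contractions, shortest-path computations, and greedy choices, and the loop in Proposition~\ref{prop:terminals} runs at most $m$ times. No numerical output of one program is an input to another, so all numbers have polynomial bit length.

\paragraph{Guessing $h$.}
Run the construction of Section~\ref{sec:general} for $\Lambda=\Lambda_0,2\Lambda_0,4\Lambda_0,\dots$. Here $\Lambda_0\geq20$ is a constant large enough that $L>k_0$ for every set $Y$ that can arise. Abandon a run if some set $Y$ has a light $j$-routing for every $k_0\le j\le L$. This is the only place where the excluded minor is used, so any run that is not abandoned returns a split of cost at most $12\Lambda$.

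By Proposition~\ref{prop:minor}, no run with $\Lambda\ge10C_1h^2$ is abandoned. Neither is any run with $12\Lambda>|U|$. So the first successful run occurs within $\OO(\log n)$ attempts and has $\Lambda=\OO(h^2)$. This completes the proof of Theorem~\ref{thm:main}.

\begin{thebibliography}{KLPT11}\small

\bibitem[AST90]{AST90} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.

\bibitem[BLR10]{BLR10} P.~Biswal, J.~R.~Lee, and S.~Rao. Eigenvalue bounds, spectral partitioning, and metrical deformations via flows. \emph{J. ACM} 57, 2010.

\bibitem[CF25]{CF25} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. \emph{STOC}, 2025.

\bibitem[CLS26]{CLS26} J.~Conroy, H.~Le, and J.~Spalding-Jamieson. $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$. arXiv:2611.00663, 2026.

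\bibitem[FKO09]{FKO09} N.~Fountoulakis, D.~K\"uhn, and D.~Osthus. Minors in random regular graphs. \emph{Random Structures Algorithms} 35, 2009.

\bibitem[Fre87]{Fre87} G.~N.~Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.} 16, 1987.

\bibitem[GHT84]{GHT84} J.~R.~Gilbert, J.~P.~Hutchinson, and R.~E.~Tarjan. A separator theorem for graphs of bounded genus. \emph{J. Algorithms} 5, 1984.

\bibitem[Gy\'a87]{Gya87} A.~Gy\'arf\'as. Problems from the world surrounding perfect graphs. \emph{Zastos. Mat.} 19, 1987.

\bibitem[KL24]{KL24} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separator theorem, subexponential algorithms, and improved hardness of recognition. \emph{SODA}, 2024.

\bibitem[KLPT11]{KLPT11} J.~A.~Kelner, J.~R.~Lee, G.~N.~Price, and S.-H.~Teng. Metric uniformization and spectral bounds for graphs. \emph{Geom. Funct. Anal.} 21, 2011.

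\bibitem[KLT22]{KLT22} T.~C.~Kwok, L.~C.~Lau, and K.~C.~Tung. Cheeger inequalities for vertex expansion and reweighted eigenvalues. \emph{FOCS}, 2022.

\bibitem[KS26]{KS26} B.~Kolbe and J.~Spalding-Jamieson. On eigenvalue bounds for bounded genus graphs and minor-free graphs. arXiv:2608.27179, 2026.

\bibitem[KTK80]{KTK80} M.~K.~Kozlov, S.~P.~Tarasov, and L.~G.~Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Comput. Math. Math. Phys.} 20, 1980.

\bibitem[Le26]{Le26} H.~Le. A separator for minor-free graphs beyond the flow barrier. arXiv:2605.05494, 2026.

\bibitem[Lin26]{Lin26} X.~Lin. On separators in $K_h$-minor-free graphs. arXiv:2610.40270, 2026.

\bibitem[LR99]{LR99} T.~Leighton and S.~Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM} 46, 1999.

\bibitem[LT79]{LT79} R.~J.~Lipton and R.~E.~Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36, 1979.

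\bibitem[Roc05]{Roc05} S.~Roch. Bounding fastest mixing. \emph{Electron. Commun. Probab.} 10, 2005.

\bibitem[RW12]{RW12} B.~A.~Reed and D.~R.~Wood. Polynomial treewidth forces a large grid-like-minor. \emph{European J. Combin.} 33, 2012.

\bibitem[Sch93]{Sch93} O.~Schramm. Square tilings with prescribed combinatorics. \emph{Israel J. Math.} 84, 1993.

\bibitem[SJ25]{SJ25} J.~Spalding-Jamieson. Reweighted spectral partitioning works: a simple algorithm for vertex separators in special graph classes. arXiv:2506.01228, 2025.

\bibitem[ST07]{ST07} D.~A.~Spielman and S.-H.~Teng. Spectral partitioning works: planar graphs and finite element meshes. \emph{Linear Algebra Appl.} 421, 2007.

\end{thebibliography}
\end{document}
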